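\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Lo}{\operatorname{Lo}_n^1}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\frakl}{\mathfrak{l}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}

\title[Discriminants of convex curves]
{Discriminants of convex curves\\ in Grassmannians and flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A convex projective curve defines a discriminant hypersurface in every variety of flags. B.~Shapiro conjectured that its topological type does not depend on the curve, and that in projective space the same holds for its smooth type. The topological statement was known for projective spaces. In this paper we settle both conjectures. The second is true. The first is true for all Grassmannians, where a single homeomorphism matches the zeros of all Wronskians of two given disconjugate equations. It is false for complete flags in $\RR^n$ exactly when $n\ge4$, and then there are infinitely many topological types.
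\end{abstract}

\maketitle

\section{Introduction}

A smooth closed curve $\gamma:S^1\to\RP^{n-1}$ is \emph{convex} if no hyperplane meets it more than $n-1$ times, counting multiplicities. Its homogeneous coordinates solve a linear differential equation of order $n$ which is disconjugate on every proper arc. The basic example is the rational normal curve, which corresponds to $y^{(n)}=0$. Let $\xi(t)$ be the osculating flag of $\gamma$. For $V$ in the real Grassmannian $G(k,n)$ put
\[ W_V(t)=\det\bigl(V,\gamma(t),\gamma'(t),\dots,\gamma^{(n-k-1)}(t)\bigr). \]
This is the Wronskian of the solutions $\ell\circ\gamma$, $\ell\in V^\perp$. Its order of vanishing at $t$ is the codimension of the Schubert cell of $\xi(t)$ containing $V$.

The Grassmann convexity conjecture \cite{ShSh} predicts that $W_V$ has at most $k(n-k)$ zeros, as it does for polynomials. The case $k=2$ was proved in \cite{SaShSh1}, and the general bound $2^{3-k}(n-k+1)^{2k-3}$ in \cite{SaShSh2}. This prediction is part of a broader expectation, that all convex curves are qualitatively alike. B.~Shapiro \cite{Sh} made it precise as follows. Let $\fG$ be a variety of complete or partial flags in $\RR^n$. The \emph{discriminant} $D_\gamma\subset\fG$ is the union, over all $t$, of the Schubert cells of $\xi(t)$ of codimension at least two.

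\begin{conjecture}\label{conj:top}
For every $\fG$ and any two convex curves, the pairs $(\fG,D_{\gamma_0})$ and $(\fG,D_{\gamma_1})$ are homeomorphic.
\end{conjecture}

\begin{conjecture}\label{conj:smooth}
For $\fG=\RP^{n-1}$ these pairs are diffeomorphic.
\end{conjecture}

Conjecture \ref{conj:top} was proved in \cite{Sh} for $\fG=\RP^{n-1}$, in answer to a question of Arnold. We prove the following.

\begin{theorem}\label{theorem:grass}
Let $\gamma_0,\gamma_1$ be convex curves in $\RP^{n-1}$ and $0<k<n$. There is a homeomorphism $h$ of $G(k,n)$ which, for every $t\in S^1$, maps each Schubert cell of $\xi_0(t)$ onto the corresponding cell of $\xi_1(t)$. In particular, Conjecture \ref{conj:top} holds for Grassmannians.
\end{theorem}

\begin{theorem}\label{theorem:smooth}
For $k=1$ one can take $h$ to be a diffeomorphism. Thus Conjecture \ref{conj:smooth} holds.
\end{theorem}

\begin{theorem}\label{theorem:flags}
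Let $n\ge4$, and suppose that the flags of $\fG$ include a line and a hyperplane. Then $\fG\smallsetminus D_\gamma$ has infinitely many connected components for some convex curve $\gamma$. For convex curves given by trigonometric polynomials, the number of components is finite but unbounded. For complete flags, Conjecture \ref{conj:top} holds if and only if $n\le3$.
\end{theorem}

Take $\gamma_1$ to be the rational normal curve. Then Theorem \ref{theorem:grass} replaces every space of solutions, continuously and bijectively, by a space of polynomials whose Wronskian has the same real zeros with the same multiplicities. It therefore contains the Grassmann convexity conjecture, although Section \ref{section:transversality} suffices for that bound. It also shows that real intersections of osculating Schubert cells, of any dimension, have the same topology for all convex curves. For the rational normal curve the zero-dimensional ones are described in \cite{MTV}; see \cite[\S5.7.3]{KP} for the history of the general case.

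Our arguments use several known ideas. Lemma \ref{lemma:trans} combines bending, as in \cite{JM}, with the persistence of convexity under deformations with fixed ends \cite{MSh, Anisov, GoSa1}. The passage from transversality to a homeomorphism is modelled on structural stability \cite{Robbin, Mane}, and Lemma \ref{lemma:dom} on the Anosov property of \cite{Labourie}. Theorem \ref{theorem:smooth} is a routine use of the division theorem, which we include because we have not found it recorded. Earlier signs that flags behave differently from subspaces appear in \cite{RSSS, GoSa1}.

\section{Convex curves}\label{section:curves}

Our notation is that of \cite{SaShSh2}. Let $\Lo$ be the group of unipotent lower triangular matrices, $\frakl_j=e_{j+1}e_j^\top$, and $J=\sum\frakl_j$. Let $F_0$ be the standard flag and $F_\infty$ the opposite one. The map $L\mapsto LF_0$ identifies $\Lo$ with the set of flags transverse to $F_\infty$. A \emph{convex arc} is a smooth curve $\Gamma$ in $\Lo$ with $\Gamma^{-1}\Gamma'=\sum\beta_j(t)\frakl_j$ and all $\beta_j>0$. Let $\Pos\subset\Lo$ be the semigroup of totally positive matrices, and write $L\ll L'$ if $L^{-1}L'\in\Pos$. We use the following standard facts.

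\begin{enumerate}
\item[(F1)] A closed curve with a nondegenerate osculating frame is convex if and only if its osculating flags are pairwise transverse \cite[Theorem 3.1]{SeSh}. The dual curve is then convex. If $\xi(u)=F_\infty$ then, after changing signs of basis vectors, $\xi=\Gamma F_0$ on $S^1\smallsetminus\{u\}$ for a convex arc $\Gamma$.
\item[(F2)] The set $\Pos$ is open and connected. Its closure contains all products of matrices $\exp(t\frakl_j)$, $t>0$. We have $L\ll L'$ if and only if a convex arc runs from $L$ to $L'$ \cite[\S5]{GoSa0}.
\item[(F3)] Convexity is an open condition, and any two convex curves are joined by a path of convex curves, after a reflection if necessary \cite{MSh}. The path can be taken smooth.
\end{enumerate}

\begin{lemma}\label{lemma:join}
Let $L_1\ll\dots\ll L_m$, and fix a germ of a convex arc through each $L_i$. There is a closed convex curve whose osculating flags run through these germs in order. Likewise, every compact convex arc is part of a closed convex curve.
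\end{lemma}

\begin{proof}
We first join germs at two points $L\ll L'$. Take a convex arc from $L$ to $L'$ and impose the germs by changing the $\beta_j$ on two very short intervals. The endpoint moves slightly. It can be restored by perturbing the $\beta_j$ on a middle interval, provided that the matrices $\Gamma(t)\frakl_j\Gamma(t)^{-1}$, for $t$ in that interval, span the Lie algebra of $\Lo$.

Let $P$ be a covector annihilating them, and put $P_{ij}=P(\Gamma e_ie_j^\top\Gamma^{-1})$ for $i>j$. Then $P_{ij}'=\beta_iP_{i+1,j}-\beta_{j-1}P_{i,j-1}$, with terms out of range omitted. Induction on $i-j$, and then on $j$, gives $P=0$.

For large $T$ we have $\exp(-TJ)\ll L_1$ and $L_m\ll\exp(TJ)$. So we can join the given data to the rational normal curve $\exp(tJ)$, $|t|\ge T$. The resulting closed curve is convex by (F1) and (F2).
\end{proof}

\section{Transversality}\label{section:transversality}

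We identify the cotangent space of $G(k,n)$ at $V$ with the space of matrices $N$ such that $\operatorname{im}N\subset V\subset\ker N$. The product of any two such matrices is zero. The covectors conormal to a Schubert cell of a flag $F$ are those which preserve $F$.

\begin{lemma}\label{lemma:trans}
Let $\xi$ be the osculating flag of a convex curve $\gamma$, and let $t_1,\dots,t_m$ be distinct. Suppose that the real matrix $N_i$ preserves $\xi(t_i)$, that $N_iN_j=0$ for all $i,j$, and that $\sum N_i=0$. Then every $N_i$ is zero.
\end{lemma}

\begin{proof}
Assume $t_1<\dots<t_m<u<t_1+2\pi$. Choose a basis with $\xi(t_1)=F_0$ and $\xi(u)=F_\infty$, in which $\xi=\Gamma F_0$ for a convex arc $\Gamma$. For $t\in[t_1,t_m]$ and $\zeta\in\RR$ put
\[ S(t)=\sum_{t_i\le t}N_i,\qquad M_\zeta(t)=(I+\zeta S(t))\,\Gamma(t). \]
At $t_i$ the matrix $M_\zeta$ is multiplied on the right by $\Gamma(t_i)^{-1}(I+\zeta N_i)\Gamma(t_i)$, which is unipotent upper triangular. Hence its leading principal minors are continuous in $(t,\zeta)$, and they equal $1$ at $t_1$. Let $Z$ be the set of $\zeta$ for which they never vanish. It is open and contains $0$.

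For $\zeta\in Z$ write $M_\zeta=LB$, with $L\in\Lo$ and $B$ upper triangular with positive diagonal. Then $L$ is continuous, $L(t_1)=I$ and $L(t_m)=\Gamma(t_m)$. Between the $t_i$ we have $M_\zeta^{-1}M_\zeta'=\sum\beta_j\frakl_j$, and therefore
\[ L^{-1}L'=\sum_j\beta_j\,B_{j+1,j+1}B_{jj}^{-1}\,\frakl_j. \]
So the entries of $L$ are nondecreasing and lie between those of $I$ and $\Gamma(t_m)$. Thus the flags $M_\zeta(t)F_0$, $\zeta\in Z$, stay in a fixed compact set of flags transverse to $F_\infty$. It follows that $Z$ is closed, and so $Z=\RR$.

The upper left entry of $M_\zeta(t)$ is affine in $\zeta$ and never zero, hence constant. This says that $S(t)\gamma(t)$ lies in the osculating hyperplane at $u$. Varying $u$ gives $S(t)\gamma(t)=0$. Varying $t$ in $(t_i,t_{i+1})$ then gives $N_1+\dots+N_i=0$ for every $i$.
\end{proof}

Thus the conormal spaces at $V$ to its Schubert cells for distinct $t$ are independent, and $W_V$ has at most $k(n-k)$ zeros with multiplicity. By Lemma \ref{lemma:join} and \cite[Lemma 2.1]{SaShSh2}, this is the Grassmann convexity conjecture.

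\section{Scales}\label{section:scales}

By (F3) we may assume that $\gamma_0$ and $\gamma_1$ belong to a smooth family $\gamma_s$, $s\in[0,1]$, of convex curves. In this section and the next, $C$ and $c$ denote positive constants depending only on the family and on $k$.

We shall examine the curves at all places and scales at once. Regard $S^1$ as the boundary of the Poincar\'e disc $\HH$. As an index set take a torsion-free cocompact Fuchsian group $\Pi$, with the word metric of a finite symmetric generating set $\Sigma$. For $p\in\Pi$ write $p(0)=(1-r_p)e^{it_p}$. Lift $\gamma_s$ to $\RR^n$ and put
\begin{gather*}
\Phi_s=(\gamma_s,\gamma_s',\dots,\gamma_s^{(n-1)}),\qquad Q_r=\operatorname{diag}(1,r,\dots,r^{n-1}),\\
g_p=g_p(s)=Q_{r_p}^{-1}\,\Phi_s(t_p)^{-1}.
\end{gather*}

\begin{lemma}\label{lemma:uniform}
\textup{(a)} The matrices $g_{p\sigma}g_p^{-1}$, for $p\in\Pi$ and $\sigma\in\Sigma$, are uniformly bounded, as are their inverses and their $s$-derivatives.

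\textup{(b)} The maps $(s,y)\mapsto g_p(s)\,\xi_s(p(y))$ on $[0,1]\times S^1$ form a relatively compact family in the uniform topology. For each $s$, every limit is the osculating flag of a convex curve.
\end{lemma}

\begin{proof}
The matrix $\Psi_r(x)=Q_r^{-1}\Phi_s(t)^{-1}\Phi_s(t+rx)Q_r$ satisfies $\Psi_r^{-1}\partial_x\Psi_r=J+O(r)$, with coefficients smooth up to $r=0$. So it is smooth in $(s,t,r,x)$, and $\Psi_0(x)=\exp(xJ)$.

For $q=p\sigma$, the numbers $(r_p/r_q)^{\pm1}$ and $x=(t_q-t_p)/r_p$ are bounded, angles being taken modulo $2\pi$. Since $g_qg_p^{-1}=\pm Q_{r_p/r_q}\Psi_{r_p}(x)^{-1}$, we get (a).

Now let $p\to\infty$, and write $p(y)=e^{i(t_p+r_px)}$ with $|r_px|\le\pi$. Along a subsequence, $x$ converges uniformly to a M\"obius map from $S^1$ to $\RR\cup\{\infty\}$. The flag in (b) is $\Psi_{r_p}(x)F_0$. If $x$ has a finite limit, the flag converges to the corresponding flag $\exp(xJ)F_0$. If $|x|\to\infty$, write it as $Q_{|x|}\Psi_\rho(\pm1)F_0$ with $\rho=r_p|x|$. By convexity the flags $\Psi_\rho(\pm1)F_0$, $0\le\rho\le\pi$, form a compact set of flags transverse to $F_0$. So the limit is $F_\infty$. Hence the maps converge uniformly to the osculating flag of the rational normal curve.
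\end{proof}

Let $|v|_p$ be the Euclidean norm of $g_pv$, and $|N|_p$ that of the matrix $g_pNg_p^{-1}$. For $z\in\HH$ choose $p(z)\in\Pi$ sending $0$ to an orbit point nearest to $z$, and put $|\cdot|_z=|\cdot|_{p(z)}$. By (a), the norms at points a bounded distance apart are comparable.

Consider a geodesic $z(\tau)$ of unit speed from $x^-$ to $x^+$. Choose a basis in which $\xi_s(x^-)=F_0$ and $\xi_s(x^+)=F_\infty$. Write $N=N^-+N^0+N^+$, with $N^-$ strictly upper triangular, $N^0$ diagonal and $N^+$ strictly lower triangular.

\begin{lemma}\label{lemma:dom}
For all $\tau$ and all $u\ge0$,
\begin{equation}\label{eq:dom}
|N^\pm|_{z(\tau\pm u)}\le Ce^{-cu}|N|_{z(\tau)}.
\end{equation}
If $N^2=0$ and $z$ lies on the segment $[z_1,z_2]$, then
\begin{equation}\label{eq:convex}
|N|_z\le C\bigl(e^{-c\dist(z,z_1)}|N|_{z_1}+e^{-c\dist(z,z_2)}|N|_{z_2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
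For $z$ on the geodesic, the points $p(z)^{-1}x^\pm$ are uniformly separated. By Lemma \ref{lemma:uniform}(b), the normalized basis $e_i/|e_i|_z$ is therefore uniformly nondegenerate for $|\cdot|_z$. So $|N|_z$ is comparable to $\max_{i,j}|N_{ij}|\,|e_i|_z/|e_j|_z$. For \eqref{eq:dom} it suffices to show that $\kappa_j(\tau)=|e_{j+1}|_{z(\tau)}/|e_j|_{z(\tau)}$ is at least halved after a fixed time.

Let $x$ be an endpoint of the geodesic perpendicular to ours at $z(\tau)$, and write $\xi_s(x)=LF_0$ with $L\in\Lo$. In the basis normalized at $z(\tau+u)$, the $j$-th subdiagonal entry of $L$ has absolute value $|L_{j+1,j}|\kappa_j(\tau+u)$. For three distinct flags of a convex curve this entry is nonzero, by (F1). So by Lemma \ref{lemma:uniform}(b) it is at least $c$ when $u=0$. As $u\to\infty$, the images of $x$ and $x^-$ under $p(z(\tau+u))^{-1}$ approach each other. By equicontinuity, the entry tends to zero uniformly. This proves \eqref{eq:dom}.

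If $N^2=0$ then $\sum N_{ii}^2=-2\tr(N^+N^-)$. Hence $|N^0|_z\le C(|N^+|_z+|N^-|_z)$, and \eqref{eq:convex} follows.
\end{proof}

\section{Approximation lemma}\label{section:approx}

Put $d=k(n-k)$. Fix $s$ and $V$, and let $T$ be the tangent space of $G(k,n)$ at $V$. The norm $|\cdot|_p$ on covectors defines an inner product $\langle\cdot,\cdot\rangle_p$ on $T$. It is the pullback by $g_p$ of the standard Riemannian metric. For a function $b:\Pi\to T$ put
\[ \|b\|=\sup_p|b(p)|_p,\qquad \|\nabla b\|=\sup_{p\in\Pi,\ \sigma\in\Sigma}|b(p\sigma)-b(p)|_p. \]
We regard elements of $T$ as constant functions. Theorem \ref{theorem:grass} rests on the following estimate, whose constant does not depend on $V$ or $s$.

\begin{lemma}\label{lemma:approx}
If $\|\nabla b\|<\infty$, there is $K\in T$ with $\|b-K\|\le C\|\nabla b\|$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:grass}]
We construct a vector field $Y(V,s)$ along which every $g_p(s)V$ moves with bounded speed, and show that it has a flow.

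\emph{Step 1: a weight.} Let $\cK=\{K\in T:\|K\|<\infty\}$. Suppose that $\chi:\Pi\to[0,1]$ is $\epsilon$-Lipschitz, that $K\in T$, and that $|K|_p\le M$ wherever $\chi(p)\ne0$. Lemma \ref{lemma:approx}, applied to $\chi K$, gives
\begin{equation}\label{eq:cut}
K'\in\cK\quad\text{with}\quad\|K'-\chi K\|\le C_1\epsilon M.
\end{equation}
Fix an integer $R>3(d+1)C_1$ and define
\[ \theta(p)=\min_{|K|_p=1}\ \max_{\dist(q,p)\le R}|K|_q,\qquad w(p)=\max(0,\,3-\theta(p)). \]
If $w(p)>0$, apply \eqref{eq:cut} to a minimizing $K$ and to $\chi=\max(0,1-\dist(\cdot,p)/R)$. We get $K_p\in\cK$ with $|K_p|_p>d/(d+1)$ and $|K_p|_q<1/(d+1)$ for $\dist(q,p)\ge R$. For $d+1$ such points at mutual distance at least $R$, these vectors would be linearly independent, whereas $\dim T=d$. Hence the support of $w$ has at most $C$ elements.

On the other hand, if $0\ne K\in\cK$ and $|K|_p\ge\|K\|/2$, then $w(p)\ge1$. So the form $(b,b')_w=\sum_pw(p)\langle b(p),b'(p)\rangle_p$ satisfies
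\begin{equation}\label{eq:coercive}
|(b,b')_w|\le C\|b\|\,\|b'\|,\qquad \|K\|^2\le4(K,K)_w\quad(K\in\cK).
\end{equation}

\emph{Step 2: the vector field.} Let $a(p)\in T$ be the value at $V$ of the vector field given by the matrix $-g_p^{-1}\partial_sg_p$. If $V(s)$ has velocity $Y$, then $g_p(s)V(s)$ has velocity $g_p(Y-a(p))$. By Lemma \ref{lemma:uniform}(a), $\|\nabla a\|\le C$. So by Lemma \ref{lemma:approx} the set $\cA=\{Y\in T:\|Y-a\|<\infty\}$ contains a vector $Y_0$ with $\|Y_0-a\|\le C$. This set is an affine space over $\cK$. Let $Y=Y(V,s)$ be its unique element such that
\[ (Y-a,K)_w=0\quad\text{for all }K\in\cK. \]
Applying \eqref{eq:coercive} to $K=Y-Y_0$ gives
\begin{equation}\label{eq:bounded}
\|Y-a\|\le C.
\end{equation}

\emph{Step 3: continuity.} Let $(V_j,s_j)\to(V,s)$, and mark the corresponding objects with $j$. For fixed $p$, the norm $|\cdot|_p$, the vector $a(p)$ and the number $w(p)$ vary continuously. By \eqref{eq:bounded} we may assume that $Y_j\to Y_\infty\in\cA$. We must show that $Y_\infty=Y$.

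Let $K\in\cK$ with $\|K\|<1$, and let $\epsilon>0$. Choose $K_j\in T_j$ converging to $K$. Choose a finitely supported $\epsilon$-Lipschitz $\chi$ equal to $1$ on the support of $w$. For large $j$, \eqref{eq:cut} gives an element of $\cK_j$ within $C_1\epsilon$ of $\chi K_j$. Therefore $|(Y_j-a_j,\chi K_j)_{w_j}|\le C\epsilon$. This sum runs over a fixed finite set, so in the limit $|(Y_\infty-a,K)_w|\le C\epsilon$. As $\epsilon$ is arbitrary, $Y_\infty=Y$.

\emph{Step 4: uniqueness of trajectories.} Embed $G(k,n)$ isometrically in a Euclidean space. Write $V_p=g_pV$ and $u_p=g_p(Y-a(p))$. Fix $s$, take a second subspace $V'$, and mark its objects with a prime. We claim that
\begin{equation}\label{eq:lip}
\sup_p|u_p-u_p'|\le C\delta,\qquad\text{where }\delta=\sup_p|V_p-V_p'|.
\end{equation}

Let $f$ be the diffeomorphism given by $g_{p\sigma}g_p^{-1}$. Then $V_{p\sigma}=f(V_p)$ and
\[ u_{p\sigma}=Df(V_p)\,u_p+(\partial_sf)(V_p). \]
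By Lemma \ref{lemma:uniform}(a), $Df$ and $\partial_sf$ are uniformly Lipschitz. Project each $u_p$ orthogonally to the tangent space at $V'_p$. The projections differ from the $u_p$ by $O(\delta)$, and they satisfy the corresponding recursion for $V'$ up to $O(\delta)$. The vectors $-g_pa'(p)$ satisfy that recursion exactly. Applying Lemma \ref{lemma:approx} to the difference gives $Y''\in\cA'$ with $|g_p(Y''-a'(p))-u_p|\le C\delta$ for all $p$.

The same argument without the term $\partial_sf$ shows the following. For each $K'\in\cK'$ with $\|K'\|\le1$ there is $K\in\cK$ with $|g_pK-g_pK'|\le C\delta$ for all $p$. Moreover $|w(p)-w'(p)|\le C\delta$, since $\theta(p)$ is determined by $V_p$ and by the bounded matrices $g_qg_p^{-1}$, $\dist(q,p)\le R$. Both weights have at most $C$ points of support. Hence
\[ (Y''-Y',K')_{w'}=(Y''-a',K')_{w'}=(Y-a,K)_w+O(\delta)=O(\delta). \]
By \eqref{eq:coercive}, $\|Y''-Y'\|\le C\delta$. This proves \eqref{eq:lip}.

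Trajectories of $Y$ exist by Peano's theorem. Along a trajectory, $u_p$ is the velocity of $V_p$. So \eqref{eq:lip} and Gronwall's inequality show that trajectories are unique in both directions of time. A continuous vector field with unique trajectories on a compact manifold generates homeomorphisms. Call them $h_s$.

\emph{Step 5: Schubert cells.} Fix $t$ and a geodesic from some $t^-$ to $t$. Let $z_j\to t$ along it, and put $p_j=p(z_j)$. In a basis with $\xi_s(t^-)=F_0$ and $\xi_s(t)=F_\infty$, let $V_\alpha(s)$ be the coordinate $k$-planes. The Schubert cells of $\xi_s(t)$ are their orbits under $\Lo$. So for a trajectory we can write $V(s)=(I+N)V_{\alpha(s)}(s)$ with $N=N^+$. By \eqref{eq:dom}, the distance from $g_{p_j}V(s)$ to $g_{p_j}V_{\alpha(s)}(s)$ tends to zero.

By Lemma \ref{lemma:uniform}(b), along a subsequence the paths $s\mapsto g_{p_j}(s)V_\alpha(s)$ converge to continuous paths, which are distinct at each $s$ for distinct $\alpha$. By \eqref{eq:bounded} the paths $s\mapsto g_{p_j}(s)V(s)$ are uniformly Lipschitz, so their limit is continuous. Hence $\alpha(s)$ is constant, and $h=h_1$ is the required homeomorphism.
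\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:approx}]
We may assume $\|\nabla b\|\le1$, and we write $b(z)=b(p(z))$. By Helly's theorem it suffices to find $K$ with $|K-b(p_i)|_{p_i}\le C$ for $d+1$ given elements $p_i$. By duality, this amounts to the inequality
\begin{equation}\label{eq:dual}
\sum_iN_i(b(p_i))\le C
\end{equation}
for all covectors $N_i$ at $V$ with $\sum N_i=0$ and $\sum|N_i|_{p_i}\le1$.

Join the points $p_i(0)$ by a shortest tree in $\HH$. It has geodesic edges, at most $2d$ in number. For an oriented edge $e$ with tail $e^-$ and head $e^+$, let $N_e$ be the sum of the $N_i$ on the side of $e^+$. The left side of \eqref{eq:dual} equals $\sum_eN_e(b(e^+)-b(e^-))$. Divide each edge into steps of length about one and use \eqref{eq:convex}. This bounds the term for $e$ by $C(|N_e|_{e^-}+|N_e|_{e^+})$. It remains to bound
\[ \mu=\max_{e,\pm}|N_e|_{e^\pm}. \]

Suppose that $\mu\to\infty$ along a sequence of such data, in which $V$ and $s$ may vary. We pass to subsequences freely. We may assume that the trees have one combinatorial type, that the maximum is attained at a fixed vertex $v$, and that the length of each edge is bounded or tends to infinity. Let $\mathcal S$ be the largest subtree containing $v$ whose edges have bounded length. Let $e_1,\dots,e_m$ be the edges leaving it, oriented outwards. Put $p=p(v)$.

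For each edge $e$ meeting $\mathcal S$, the matrices $\mu^{-1}g_pN_eg_p^{-1}$ are bounded. Let $M_e$ be their limit. At least one $M_e$ is nonzero, and all products $M_eM_{e'}$ vanish. The contributions of the $N_i$ located in $\mathcal S$ tend to zero. Hence $\sum_jM_{e_j}=0$, and every $M_e$ is, up to sign, a sum of some of the $M_{e_j}$.

The segments $p^{-1}e_j$ converge to rays, with endpoints $x_j\in S^1$. These points are distinct. Indeed, two asymptotic rays stay a bounded distance apart. We could then delete a long initial piece of one edge and attach the rest of it to the other edge by a segment of bounded length. This would shorten the tree.

By Lemma \ref{lemma:uniform}(b), the curves $g_p\circ\xi_s\circ p$ converge uniformly to the osculating flag $\xi$ of a convex curve. Decompose $N_{e_j}$ with respect to the geodesic containing $e_j$. By \eqref{eq:dom}, the norm of $N_{e_j}^-$ at the tail of $e_j$ is $o(\mu)$. The remainder $N_{e_j}-N_{e_j}^-$ preserves the flag at the forward endpoint of the geodesic. Therefore $M_{e_j}$ preserves $\xi(x_j)$. Lemma \ref{lemma:trans} now gives $M_{e_j}=0$ for all $j$, a contradiction.
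\end{proof}

\section{Projective spaces}

\begin{proof}[Proof of Theorem \ref{theorem:smooth}]
Let $W(x,s,t)$ be the Wronskian of the point $x\in\RP^{n-1}$ with respect to $\gamma_s$, written in an affine chart. It suffices to find a smooth vector field $Y(x,s)$ such that $(\partial_s+Y)W$ is a smooth multiple of $W$. The flow of $Y$ then preserves the order of vanishing of $W$ at each $t$, and this order determines the Schubert cell. The condition on $Y$ is preserved by partitions of unity, so we work near one point $(x_0,s_0)$.

Let $t_i$ be the zeros of $W(x_0,s_0,\cdot)$, with multiplicities $m_i$. By the division theorem \cite{Malgrange}, near $(x_0,s_0,t_i)$ every smooth function is a smooth multiple of $W$ plus a remainder $\sum_{j<m_i}f_{ij}(x,s)(t-t_i)^j$ with smooth coefficients. At $(x_0,s_0)$ the $f_{ij}$ are the Taylor coefficients of the function.

The dual curve is convex and $\sum m_i<n$. So these Taylor coefficients take arbitrary values on the span of $W$ and its $n-1$ partial derivatives in $x$, while they vanish on $W$ itself. Hence the remainders of the partial derivatives form a matrix of rank $\sum m_i$ near $(x_0,s_0)$. We can therefore choose the components of $Y$ smoothly so as to cancel the remainders of $\partial_sW$.
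\end{proof}

\section{Flags}

For $L_1,\dots,L_m\in\Lo$ put
\[ \Delta_{ij}=(L_i^{-1}L_j)_{n1},\qquad \delta_m(L_1,\dots,L_m)=\det(\Delta_{ij}). \]
The number $\Delta_{ij}$ is the value of an equation of the hyperplane of $L_iF_0$ on a vector spanning the line of $L_jF_0$. So when $L_i$ moves in the direction $L_i\frakl_j$, only the $i$-th column changes if $j=1$, only the $i$-th row changes if $j=n-1$, and nothing changes otherwise.

\begin{lemma}\label{lemma:chain}
For $n\ge4$ there are $L_1\ll\dots\ll L_{n-1}$ with $\delta_{n-1}=0$ such that, for each $i$, the derivatives of $\delta_{n-1}$ along $L_i\frakl_1$ and $L_i\frakl_{n-1}$ are nonzero and of opposite signs.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:flags}]
\emph{The curve.} Let $f$ be a smooth function near $L_i$ which vanishes at $L_i$ and has the same differential there as $\delta_{n-1}$ in its $i$-th argument. Let $g$ be a smooth function of one variable with $g(0)=g'(0)=0$. We claim that some germ of a convex arc through $L_i$ satisfies $f(\Gamma(t))=g(t)$. Indeed, put $\beta_j=1$ for $j>1$ and solve $(f\circ\Gamma)'=g'$ for $\beta_1$. This gives a smooth differential equation for $\Gamma$, and $\beta_1(0)>0$ by Lemma \ref{lemma:chain}.

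For $i\ge2$, apply this to $\delta_{n-1}$ as a function of its $i$-th argument, with $g=Mt^2$. The velocities $\Gamma_i'(0)$ of the resulting germs do not depend on $M$. So for large $M$ the function $\delta_{n-1}(L,\Gamma_2(t_2),\dots,\Gamma_{n-1}(t_{n-1}))$ has a nondegenerate minimum at $t=0$ when $L=L_1$. Let $f(L)$ be its local minimum value for $L$ near $L_1$. Apply the claim to $f$, with $g(t)=e^{-1/t^2}\sin(1/t)$, to obtain $\Gamma_1$. Let $\gamma$ be a closed convex curve containing all these germs (Lemma \ref{lemma:join}).

For $a,b$ in a small open cube $B\subset\RR^{n-1}$ about $0$, put
\[ R(a,b)=\det\Bigl(\bigl(\Gamma_i(a_i)^{-1}\Gamma_j(b_j)\bigr)_{n1}\Bigr)_{i,j},\qquad \delta(a)=R(a,a). \]
By the Morse lemma with a parameter, $\delta=g(a_1)+|u|^2$ in suitable coordinates $(a_1,u)$. So the set $\{\delta<0\}$ has infinitely many components shrinking to $0$. By Lemma \ref{lemma:chain} we may choose $B$, signs $\epsilon_j$ and $c>0$ such that $\epsilon_j\partial R/\partial b_j\ge c$ on $B\times B$.

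\emph{The components.} Let $x(a)$ be the common point of the osculating hyperplanes at the parameters $a_i$. Let $H(b)$ be the hyperplane through the points of $\gamma$ with parameters $b_j$. By convexity these maps are injective, so they are charts on $\RP^{n-1}$ and its dual. Moreover $x(a)\in H(b)$ if and only if $R(a,b)=0$. For a component $U$ of $\{\delta<0\}$ close to $0$, let
\[ O_U=\{(a,b):\ a\in U,\quad R(a,b)=0,\quad \epsilon_j(b_j-a_j)>0\text{ for all }j\}. \]
This is an open subset of the variety of incident pairs $x\in H$. It is nonempty by the intermediate value theorem. On it we have
\[ c\sum_j|b_j-a_j|\le R(a,b)-R(a,a)=-\delta(a). \]
Hence its closure is compact in $B\times B$, and every boundary point has $a_j=b_j$ for some $j$.

If $a_j=b_j$, then every flag containing $x(a)$ and $H(b)$ lies in two different Schubert divisors of one osculating flag, and so belongs to $D_\gamma$. Thus the preimage of $O_U$ in $\fG$ is a nonempty open set with boundary in $D_\gamma$. Since $D_\gamma$ has measure zero, this preimage contains a component of $\fG\smallsetminus D_\gamma$. Different $U$ give disjoint sets, so there are infinitely many components.

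Any finite number of the sets $U$ can be enclosed in disjoint small cylinders on whose boundaries $\delta>0$. So they persist under small perturbations of $\gamma$, as does the bound on $\partial R/\partial b_j$. Approximating $\gamma$ by trigonometric polynomials, we obtain convex curves with arbitrarily many components. For these curves $D_\gamma$ is semialgebraic, and the number of components is finite.

\emph{Small $n$.} For $n=2$ the discriminant is empty. For $n=3$ the variety of complete flags is the projectivized tangent bundle of $\RP^2$. The discriminant consists of the flags whose point lies on $\gamma$ or whose line is tangent to $\gamma$. The diffeomorphism of Theorem \ref{theorem:smooth} maps $\gamma_0$ to $\gamma_1$ and tangent lines to tangent lines. So its differential maps $D_{\gamma_0}$ onto $D_{\gamma_1}$.
\end{proof}

To prove Lemma \ref{lemma:chain} we need a version of Sylvester's bound for the real roots of a sum of powers of linear forms. Let $y_s$ be a nonzero solution $\ell\circ\gamma$ vanishing to order $n-1$ at $s$.

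\begin{lemma}\label{lemma:sylvester}
Let $2\le m\le n$, let $s_1,\dots,s_m$ be distinct, and let all $c_i\ne0$. Then $y=\sum c_iy_{s_i}$ has at most $m$ zeros, counted with multiplicity.
\end{lemma}

\begin{proof}
If $m=2$, then $(y/y_{s_1})'$ can vanish only at $s_2$, and $y$ is nonzero at $s_1$ and $s_2$. So $y$ has at most two zeros.

For $m>2$, intersect the tangent lines of $\gamma$ with the osculating hyperplane at $s_1$. This gives a convex curve in $\RP^{n-2}$ \cite[Lemma 1.3]{Sh}, whose solutions are the functions
\[ \tilde y=(y_{s_1}y'-y_{s_1}'y)\big/\sin^{n-2}\tfrac{t-s_1}{2}. \]
For $i>1$, the function $\tilde y_{s_i}$ vanishes to order $n-2$ at $s_i$. By induction, $\tilde y$ has at most $m-1$ zeros. The functions $y$ and $\tilde y$ have the same order at $s_1$. On the rest of the circle, Rolle's theorem for $y/y_{s_1}$ shows that $y$ has at most one more zero than $\tilde y$.
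\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:chain}]
By (F2) the set of chains $L_1\ll\dots\ll L_m$ is connected, and by Lemma \ref{lemma:join} each chain lies on a closed convex curve.

Suppose that $2\le m\le n$ and $m\equiv n\pmod2$. Then $\delta_m\ne0$ on chains. Indeed, a relation among the rows involves at least two of them, and gives a solution as in Lemma \ref{lemma:sylvester} with $m$ distinct zeros. The total number of zeros of any solution has the parity of $n-1$. So this one has at least $m+1$, which is impossible.

To find signs we evaluate $\delta_m$ on limits of chains. Take each $L_i^{-1}L_{i+1}$ to be the product of the matrices $\exp(\frakl_j)$ along a word $A_i$ in the letters $1,\dots,n-1$. Let $i<j$. Then $\Delta_{ij}$ counts the subwords $(n-1,\dots,1)$ of $A_i\cdots A_{j-1}$, and $(-1)^{n-1}\Delta_{ji}$ counts the subwords $(1,\dots,n-1)$.

For $3\le m\le n$ take
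\[ A_1=(n-1,\dots,1,\ 1,\dots,n-m+1),\qquad A_i=(n-1,\dots,1)\quad(i>1). \]
Then all $\Delta_{i,i+1}$ are positive, and $\Delta_{m1}$ is the only nonzero entry on or below the diagonal. So $\delta_m$ has sign $(-1)^{m+n}$. Also $\delta_2=-\Delta_{12}\Delta_{21}$ has sign $(-1)^n$ on chains. We conclude that $\delta_n$ and $\delta_{n-2}$ are positive on all chains, and that $\delta_{n-1}$ is negative on some chain.

If $n$ is even and $L_i=\exp(iJ)$, the matrix $(\Delta_{ij})$ of order $n-1$ is skew-symmetric, so $\delta_{n-1}=0$. If $n$ is odd, put $m=n-1\ge4$ and $A=(2,1,m,m-1,\dots,3)$. Take $A_1=(1)A$, $A_{m-1}=A(m)$, and $A_i=A$ otherwise. The nonzero entries are now $\Delta_{ij}$ for $j\ge i+2$, together with $\Delta_{m-1,1}$, $\Delta_{m1}$ and $\Delta_{m2}$. Only the even permutation $i\mapsto i+2\pmod m$ contributes to the determinant, so $\delta_{n-1}>0$. By connectedness, $\delta_{n-1}$ vanishes on some chain in this case too.

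Take such a chain, lying on a convex arc with $L_j=\Gamma(t_j)$. Fix $i$ and insert the point $\Gamma(t_i+\epsilon)$. Let $M'$ and $M''$ be the determinants obtained from $\delta_{n-1}$ by using this point in place of $L_i$ in the $i$-th row only, and in the $i$-th column only. Since $\delta_{n-1}=0$, the Desnanot--Jacobi identity reads
\[ \delta_n\,\delta_{n-2}=-M'M'', \]
where $\delta_n$ involves all $n$ points and $\delta_{n-2}$ omits both $L_i$ and the new one. Now $\delta_n$ is the product of the determinant of $n$ points of the curve and that of $n$ osculating hyperplanes. By convexity, each of them vanishes to exactly first order in $\epsilon$. Hence $M'M''/\epsilon^2$ has a negative limit as $\epsilon\to0^+$. This limit is $\beta_1(t_i)\beta_{n-1}(t_i)$ times the product of the two derivatives in the statement.
\end{proof}

\begin{remark}
The proof of Theorem \ref{theorem:grass} uses in an essential way that covectors at one point of a Grassmannian have zero products. This fails in every other variety of flags. Our results leave Conjecture \ref{conj:top} undecided for flags with at least two steps which do not include both a line and a hyperplane. We also make no claim about the smoothness of $h$ when $1<k<n-1$.
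\end{remark}

\begin{thebibliography}{99}

\bibitem{Anisov} S.~S. Anisov, \emph{Convex curves in $\RP^n$}, Proc. Steklov Inst. Math. 221 (1998), 3--39.

\bibitem{GoSa0} V. Goulart and N. Saldanha, \emph{Locally convex curves and the Bruhat stratification of the spin group}, Israel J. Math. 242 (2021).

\bibitem{GoSa1} V. Goulart and N. Saldanha, \emph{Stratification of spaces of locally convex curves by itineraries}, arXiv:1907.01659.

\bibitem{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in: Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem{KP} S. Karp and K. Purbhoo, \emph{Universal Pl\"ucker coordinates for the Wronski map and positivity in real Schubert calculus}, arXiv:2309.04645.

\bibitem{Labourie} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006), 51--114.

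\bibitem{Malgrange} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford University Press, 1966.

\bibitem{Mane} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds}, Trans. Amer. Math. Soc. 229 (1977), 351--370.

\bibitem{MTV} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. 22 (2009), 909--940.

\bibitem{Robbin} J. Robbin, \emph{A structural stability theorem}, Ann. of Math. 94 (1971), 447--493.

\bibitem{RSSS} J. Ruffo, Y. Sivan, E. Soprunova and F. Sottile, \emph{Experimentation and conjectures in the real Schubert calculus for flag manifolds}, arXiv:math/0507377.

\bibitem{SaShSh1} N. Saldanha, B. Shapiro and M. Shapiro, \emph{Grassmann convexity and multiplicative Sturm theory, revisited}, arXiv:1902.09741.

\bibitem{SaShSh2} N. Saldanha, B. Shapiro and M. Shapiro, \emph{Finiteness of rank for Grassmann convexity}, C. R. Math. 361 (2023), 445--451; numbering as in arXiv:2110.07389.

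\bibitem{SeSh} V. Sedykh and B. Shapiro, \emph{On two conjectures concerning convex curves}, arXiv:math/0208218.

\bibitem{Sh} B. Shapiro, \emph{Discriminants of convex curves are homeomorphic}, Proc. Amer. Math. Soc. 126 (1998), 1923--1930; statements and numbering as in arXiv:dg-ga/9608007.

\bibitem{ShSh} B. Shapiro and M. Shapiro, \emph{Projective convexity in $\mathbb P^3$ implies Grassmann convexity}, Internat. J. Math. 11 (2000), 579--588.

\bibitem{MSh} M.~Z. Shapiro, \emph{Topology of the space of nondegenerate curves}, Russian Acad. Sci. Izv. Math. 43 (1994), 291--310.

\end{thebibliography}

\end{document}
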